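# The $C^\alpha$ regularity of ultraparabolic equations with measurable diffusion and critically rough drift

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hölder continuity and the Harnack inequality for weak solutions of ultraparabolic equations of any number of steps, when both the diffusion matrix and the Hörmander brackets of the drift are merely measurable. In the remaining variables the drift is Hölder continuous with the scaling-critical exponents, without smallness, and its divergence obeys a weak bound. None of these exponents can be lowered. For kinetic equations the thresholds are $1/3$ for incompressible transport and $2/3$ for compressible transport, and below them we construct discontinuous solutions.

**Keywords:** ultraparabolic equations, rough drift, $C^\alpha$ regularity, Harnack inequality

## 1. Introduction

An ultraparabolic equation diffuses in some variables and relies on a drift to regularize the others. For Kolmogorov operators the diffusion coefficients may be merely measurable. This paper asks how rough the drift may be.

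A model case is
$$\partial_tu+(v+U(t,v,y))\cdot D_yu=\operatorname{div}_v(AD_vu),\tag{1.1}$$
with $A$ measurable and elliptic and $|D_vU|\le 1/2$. For $U=0$ this is the kinetic Fokker–Planck equation, which also arises from Prandtl's equation in Crocco variables. The field $U$ may represent a carrier flow that is far from smooth.

For linear drifts, local boundedness is due to Pascucci and Polidoro [17] and to Cinti, Pascucci and Polidoro [7]. Wang and Zhang [19] proved Hölder continuity for any number of steps. Golse, Imbert, Mouhot and Vasseur [12] obtained the kinetic Harnack inequality; see [1, 2, 13, 14] for other proofs and for more steps. Nonlinear drifts were treated in [20], for two space variables, and by Zhu [21], for a $C^1$ function of $v$ with constants depending on the continuity of its gradient. Dietert and Hirsch [10] consider smooth vector fields, assuming estimates for the smooth operator. In all these Hölder and Harnack estimates the drift is at least $C^1$.

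Write $x=(x_0,\dots,x_d)\in\mathbb R^N$ with $x_k\in\mathbb R^{m_k}$ and $d\ge1$. Let $D_k$ and $\operatorname{div}_k$ act on $x_k$, and set
$$\delta_rx=(rx_0,r^3x_1,\dots,r^{2d+1}x_d),\qquad |x|_*=\max_k|x_k|^{1/(2k+1)} .$$
For a locally bounded measurable field $b=(0,b_1,\dots,b_d)$ on $\mathbb R^{N+1}$ we study
$$Yu\equiv\partial_tu+b\cdot Du=\operatorname{div}_0(AD_0u)+c\cdot D_0u\tag{1.2}$$
under the following assumptions.

$(H_1)$ $A$ and $c$ are measurable, $|A|+|c|\le\lambda$, and $A\xi\cdot\xi\ge|\xi|^2/\lambda$.

$(H_2)$ $|b_k(t,x)-b_k(t,y)|\le\lambda|x-y|_*^{2k-1}$ whenever $|x-y|_*\le1$.

$(H_3)$ $D_{k-1}b_k\in\mathcal E_k$ a.e., where $\mathcal E_k$ is a compact convex set of $m_k\times m_{k-1}$ matrices of rank $m_k$.

$(H_4)$ For some $\sigma\in[0,1)$, the distribution $q=\operatorname{div}b$ satisfies
$$\Big|\int q(t,x+\delta_ry)\psi(y)\,dy\Big|\le\lambda r^{-\sigma}\|\psi\|_{C^1}\qquad(0<r\le1,\ \psi\in C_c^1(\{|y|_*<1\})).$$

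Condition $(H_2)$ says that $b_k$ is independent of $x_0,\dots,x_{k-2}$, Lipschitz in $x_{k-1}$, and Hölder of exponent $\frac{2k-1}{2j+1}$ in $x_j$ for $j\ge k$. Condition $(H_4)$ holds if $q$ is bounded. Integration by parts shows that it also holds if each $b_k$ is Hölder in $x_k$ with exponent greater than $\frac{2k}{2k+1}$. In particular, the constant drift matrix of [19] may be replaced by a bounded measurable Jacobian of the same block shape satisfying $(H_3)$. No continuity in time is required.

Condition $(H_3)$ comes from Delarue and Menozzi [9]. The exponents in $(H_2)$ are the thresholds of Chaudru de Raynal and Menozzi [5] for weak uniqueness of degenerate SDEs. They work strictly above the thresholds, with Hölder continuous diffusion and Hölder continuous $D_{k-1}b_k$, and note that their method reaches neither the critical exponents nor rougher brackets. The exponent $2/3$ appears for strong uniqueness in [4].

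Let $H^\theta$ be the space with norm $\|(1+|\xi|_*)^\theta\hat f\|_{L^2}$. Let $\|\cdot\|_\theta$ be the norm of $L^2(\mathbb R;H^\theta)$, put $\|\cdot\|=\|\cdot\|_0$, and fix $s=(1+\sigma)/2$. We interpret
$$Yu=\partial_tu+\operatorname{div}(bu)-qu .$$
Call $u$ *admissible* if $u,D_0u\in L^2_{loc}$. When $q$ is not a bounded function, we also require that $u$ be locally in $L^2(H^s)$, which gives $qu$ a meaning (Lemma 2.1). A *weak solution* is an admissible $u$ satisfying (1.2) in distributions.

Through every point passes an integral curve, $\dot\gamma=b(t,\gamma)$, in general not unique. For any such curve let
$$\mathcal C_r=\mathcal C_r(t_0,\gamma)=\{|t-t_0|<r^2,\ |x-\gamma(t)|_*<r\},$$
$$P_r^\pm=\{r^2\le\pm(t-t_0)\le2r^2,\ |x-\gamma(t)|_*\le r\}.$$
Unless indicated, constants depend only on $d,m_k,\lambda,\sigma$ and the sets $\mathcal E_k$. Our main result is the following.

**Theorem 1.1.** *Under $(H_1)$–$(H_4)$, every weak solution of (1.2) is locally Hölder continuous. There are $\alpha,r_0,R_0,C>0$ such that, for $r\le r_0$:*

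*(a) if $u$ is a weak solution in $\mathcal C_r$, then*
$$\operatorname*{osc}_{\mathcal C_\rho}u\le C\Big(\frac\rho r\Big)^\alpha\Big(\frac1{|\mathcal C_r|}\int_{\mathcal C_r}u^2\Big)^{1/2}\qquad(0<\rho\le r/2);\tag{1.3}$$

*(b) if $u\ge0$ is a weak solution in $\mathcal C_{R_0r}$, then $\sup_{P_r^-}u\le C\inf_{P_r^+}u$.*

The proof rests on the next theorem. It recovers the full gain of $1/(2k+1)$ derivatives in $x_k$, which for free transport is Bouchut's theorem [3]. See [22] for averaging lemmas with rough transport.

**Theorem 1.2.** *Assume $(H_2)$–$(H_4)$. Let $w$ be admissible and $Yw=\operatorname{div}_0F+g$, where $w,F,g\in L^2$ have compact support. Then*
$$\|w\|_1\le C(\|w\|+\|D_0w\|+\|F\|+\|g\|).\tag{1.4}$$
*For every $\Phi\in C^2(\mathbb R)$ with $\Phi',\Phi''$ bounded,*
$$Y\Phi(w)=\operatorname{div}_0(\Phi'(w)F)+\Phi'(w)g-\Phi''(w)F\cdot D_0w .\tag{1.5}$$

The assumptions on the drift are sharp.

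**Theorem 1.3.** *(a) Let all $m_l=2$ and $1\le k\le j\le d$. Let $\omega$ be a concave modulus of continuity with $\limsup_{h\to0}\omega(h)h^{-(2k-1)/(2j+1)}=\infty$. If $b_k$ is allowed the modulus $\omega$ in $x_j$, then (1.3) fails to hold uniformly, even for $A=I$ and smooth $b$ with $\operatorname{div}b=0$.*

*(b) For $0<\beta<1/3$ there is a divergence-free $U(y)\in C^\beta(\mathbb R^2)$ for which (1.1), with $A=I$, has a bounded discontinuous weak solution.*

*(c) Let $v,y\in\mathbb R$, $0<\beta<2/3$ and $\eta>0$. There are coefficients with*
$$|A-1|+|U|+|U_v|+[U]_{C_y^\beta}\le\eta$$
*and a bounded solution of (1.1) in $\{|t|,|v|<1\}$ with $u_v\in L^2_{loc}$, all smooth for $t\ne0$, such that $u\to\operatorname{sign}v$ as $t\to0$. Moreover, (1.3) fails for smooth coefficients if $(H_4)$ is assumed with any $\sigma>1$.*

Thus for incompressible $U$ in (1.1), the Hölder estimate holds on the class with modulus $\omega$ exactly when $\omega(h)=O(h^{1/3})$. For compressible $U$ the threshold is $2/3$, although scaling predicts $1/3$. We leave the endpoint $\sigma=1$ open. The exponent $\alpha$ comes from a compactness argument and is not explicit.

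No fundamental solution is available here, and the drift does not become linear under blow-up. We instead apply Kohn's commutator argument [15] to each dyadic frequency block, with a nonlinear multiplier that never differentiates the bracket. The resulting estimate tolerates $L^1$ sources, so Maz'ya's truncation makes it usable in De Giorgi's iteration. Positivity is spread by Kruzhkov's logarithmic transform [16], as in [13, 19], with a rigidity lemma in place of the Poincaré inequality. The chain rule uses the commutator of Constantin, E and Titi [8], at the endpoint as in [6].

## 2. Some Preliminary Estimates

Let $Q=\sum(2k+1)m_k$. The function $|\cdot|_*$ satisfies the triangle inequality. By Plancherel's theorem,
$$\|f(\cdot+y)-f\|_{L^2}\le C|y|_*^\theta\|f\|_{H^\theta}\qquad(0<\theta\le1),\tag{2.1}$$
$$\|f\|_{H^s}^2\approx\|f\|_{L^2}^2+\int\|f(\cdot+y)-f\|_{L^2}^2\,|y|_*^{-Q-2s}dy .\tag{2.2}$$
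Hence $H^s$ is preserved by smooth cut-offs and by composition with Lipschitz functions vanishing at $0$. It is contained in the Euclidean Sobolev space of order $s/(2d+1)$, and so in $L^{p_0}$ for some $p_0>2$.

For a Schwartz function $\psi$ put $\psi_j=2^{jQ}\psi(\delta_{2^j}\cdot)$. Fix an even $\varphi$ with $\hat\varphi=1$ on $\{|\xi|_*\le1\}$ and $\hat\varphi=0$ on $\{|\xi|_*\ge2\}$. Set $S_jf=\varphi_j*f$, $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. All convolutions are in $x$.

Let $[q]\le\lambda$ be the best constant in $(H_4)$. Subdividing segments in $(H_2)$, and using a partition of unity in $(H_4)$, we get for $j\ge0$
$$|b_k(t,x+\delta_{2^{-j}}y)-b_k(t,x)|\le C2^{-j(2k-1)}(1+|y|)^{2d},\qquad\|S_jq\|_{L^\infty}\le C[q]2^{j\sigma}.\tag{2.3}$$
In particular $\|b_k-S_jb_k\|_{L^\infty}\le C2^{-j(2k-1)}$.

**Lemma 2.1.** *For $f,g\in H^s$ the limit $\langle q,fg\rangle=\lim_n\int S_nq\,fg$ exists, and defines $qf\in H^{-s}$. Moreover*
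$$\|qf\|_{H^{-s}}\le C[q]\|f\|_{H^s},\qquad\|(q-S_nq)f\|_{H^{-s}}\le C2^{-(s-\sigma)n}\|f\|_{H^s}.$$

*Proof.* By (2.1), $\|\Delta_j(fg)\|_{L^1}\le C2^{-js}\|f\|_{H^s}\|g\|_{H^s}$. Since $\int\Delta_jq\,fg=\int S_{j+1}q\,\Delta_j(fg)$, it remains to use (2.3) and sum over $j$. ∎

For a unit vector $\xi\in\mathbb R^{m_k}$, the compact convex set $\{M^T\xi:M\in\mathcal E_k\}$ does not contain $0$, so it can be separated from $0$. A partition of unity on the sphere then gives a Lipschitz, positively $1$-homogeneous map $E_k:\mathbb R^{m_k}\to\mathbb R^{m_{k-1}}$, smooth away from $0$, such that
$$\xi\cdot ME_k(\xi)\ge|\xi|^2\qquad(M\in\mathcal E_k).\tag{2.4}$$

**Lemma 2.2.** *Let $\tilde b=(0,\tilde b_1,\dots,\tilde b_d)$ be locally bounded and smooth in $x$, with $|D\tilde b|\le C$. Suppose it satisfies $(H_3)$ and that $\tilde b_l$ is independent of $x_0,\dots,x_{l-2}$. Let $f$ be compactly supported and absolutely continuous in $t$, with values in the Schwartz class, and let*
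$$Zf\equiv\partial_tf+\tilde b\cdot Df=g'+g''.$$
*Suppose $f,g',g''$ have spatial spectrum in $\{|\xi|_*\le C\}$, and that of $f$ lies in $\{|\xi|_*\ge1/2\}$. Then for every $\eta>0$,*
$$\|f\|\le\eta\|g'\|+C_\eta\big(\|D_0f\|+\|f\|_{L^\infty}^{1/2}\|g''\|_{L^1}^{1/2}\big).$$

*Proof.* Put $g=g'+g''$. For $k\ge1$,
$$D_{k-1}g=ZD_{k-1}f+(D_{k-1}\tilde b_k)^TD_kf+\sum_{l<k}(D_{k-1}\tilde b_l)^TD_lf .$$
Multiply by $E_k(D_kf)$ and integrate. In the terms containing $D_{k-1}g$ and $Z$, integrate by parts, noting that $|ZE_k(D_kf)|\le C(|D_kg|+|Df|)$. By (2.4),
$$\|D_kf\|^2\le C\int\Big(|g||D_kD_{k-1}f|+|D_{k-1}f||D_kg|+|Df|\sum_{l<k}|D_lf|\Big).$$
Let $X_k=\sum_{l\le k}\|D_lf\|^2$, $P=\|f\|+\|g'\|$ and $T=\|f\|_{L^\infty}\|g''\|_{L^1}$. Bernstein's inequality gives
$$X_k\le X_{k-1}+CX_{k-1}^{1/2}P+CT\le\eta P^2+C_\eta(X_{k-1}+T).$$
Choosing $\eta$ successively for $k=d,\dots,1$, we obtain $X_d\le\eta P^2+C_\eta(X_0+T)$ for any $\eta>0$. Finally $\|f\|^2\le CX_d$, because the spectrum of $f$ avoids the origin. ∎

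**Lemma 2.3.** *Let $w$ be admissible and $Yw=\operatorname{div}_0F+g$, with $w,F,g$ compactly supported and $F\in L^2$.*

*(i) If $g\in L^2$, then (1.4) holds.*

*(ii) If $g\in L^1$ and $w\in L^\infty\cap L^2(H^s)$, then for every $\varepsilon>0$,*
$$\|w\|_s^2\le\varepsilon\big(\|D_0w\|^2+\|F\|^2+\|w\|_{L^\infty}\|g\|_{L^1}\big)+C_\varepsilon\|w\|^2 .$$

*Proof.* Write $\partial_tw+\operatorname{div}(bw)=G+g''$. In case (i) take $G=\operatorname{div}_0F+qw+g$, $g''=0$ and $T=0$. In case (ii) take $G=\operatorname{div}_0F+qw$, $g''=g$ and $T=\|w\|_{L^\infty}\|g\|_{L^1}$. In both cases $\|G\|_{-1}<\infty$.

Let $w_j=\Delta_jw$ and $a_j=2^j\|w_j\|$. Fix a Schwartz function $\psi\ge0$ with integral $1$ and compact spectrum. For $j\ge1$ put $\tilde b=\psi_j*b$, which satisfies $(H_3)$ by convexity. Then
$$\partial_tw_j+\tilde b\cdot Dw_j=\Delta_jG+\Delta_jg''+\sum_iR_{ji},\qquad R_{ji}=\tilde b\cdot D\Delta_jw_i-\Delta_j\operatorname{div}(bw_i).$$
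We estimate $R_{ji}$ in three ranges. In the last two, $\Delta_jw_i=0$.

If $|i-j|\le3$ and $\phi_j$ is the kernel of $\Delta_j$, then
$$R_{ji}(x)=\sum_k\int D_k\phi_j(y)\cdot\big(\tilde b_k(x)-b_k(x-y)\big)w_i(x-y)\,dy .$$
By (2.3), $\|R_{ji}\|\le C4^j\|w_i\|$.

If $i\ge j+4$, the location of the spectra lets us replace $b$ by $b-S_{i-4}b$. Hence
$$\|R_{ji}\|\le C\sum_{k\ge1}2^{j(2k+1)}2^{-i(2k-1)}\|w_i\|\le C4^j2^{j-i}\|w_i\|.$$

If $i\le j-4$, we may replace $b$ by $b'=(S_{j+2}-S_{j-4})b$. Expanding $\operatorname{div}(b'w_i)$ and using (2.3),
$$\|R_{ji}\|\le C\Big(\sum_{k\ge1}2^{-j(2k-1)}2^{i(2k+1)}+2^{j\sigma}\Big)\|w_i\|\le C4^j2^{-(2-\sigma)(j-i)}\|w_i\|.$$

Rescale by $(t,x)\mapsto(4^{-j}t,\delta_{2^{-j}}x)$. By (2.3), the rescaled $\tilde b$ has a gradient bounded independently of $j$, so Lemma 2.2 applies to $w_j$. Scaling back gives
$$a_j\le C\eta\sum_i\mu_{i-j}a_i+C_\eta e_j,\qquad e_j=2^{-j}\|\Delta_jG\|+\|D_0w_j\|+T^{1/2}.$$
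Here $\mu_n=4^{-n}$ for $n\ge0$ and $\mu_n=2^{(1-\sigma)n}$ for $n<0$. For $j=0$ we take $e_0=\|w_0\|$.

The operator with matrix $(\mu_{i-j})$ is bounded on $\ell^2$, on $\ell^\infty$, and on the space of sequences that are $O(2^j)$. The sequence $a$ lies in the last space because $w\in L^2$. For small $\eta$ we may therefore iterate the inequality, and the remainder tends to zero. Thus $\|a\|_{\ell^p}\le C\|e\|_{\ell^p}$ for $p=2$ and $p=\infty$.

In case (i), take $p=2$. We get $\|w\|_1<\infty$, and (1.4) with the extra term $C\|qw\|_{-1}\le C\|w\|_s$ on the right. That term is absorbed by interpolation. In case (ii), take $p=\infty$ to get
$$\sup_ja_j\le C\big(\|w\|_s+\|D_0w\|+\|F\|+T^{1/2}\big),$$
and conclude from $\|w\|_s\le\varepsilon\sup_ja_j+C_\varepsilon\|w\|$. ∎

**Proof of Theorem 1.2.** It remains to prove (1.5). Since $Y1=0$, we may assume $\Phi(0)=0$. Put $w^n=S_nw$, $b^n=S_nb$ and $q^n=S_nq$. Then
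$$\partial_tw^n+b^n\cdot Dw^n=S_n(\operatorname{div}_0F+g)+\big[S_n(qw)-q^nw^n\big]-\operatorname{div}r^n,\tag{2.5}$$
where
$$r^n(x)=\int\varphi_n(y)\big(b(x-y)-b^n(x)\big)\big(w(x-y)-w(x)\big)\,dy .$$
Multiply (2.5) by $\chi\Phi'(w^n)$, where $\chi$ is a test function, and integrate. This multiplier is bounded in $L^2(H^s)$, while the bracket tends to zero in $L^2(H^{-s})$ by Lemma 2.1.

By (2.1) and (2.3), $\|r_k^n\|\le C4^{-kn}\|w\|_1$. For $k\ge1$, Plancherel's theorem and dominated convergence give $\|D_kw^n\|=o(4^{kn})$. Since $r_0^n=0$, the contribution of $r^n$ vanishes in the limit.

The left side equals
$$-\int\Phi(w^n)(\partial_t\chi+b^n\cdot D\chi+q^n\chi).$$
It converges to $\langle Y\Phi(w),\chi\rangle$, because $\Phi(w^n)\to\Phi(w)$ weakly in $L^2(H^s)$ and $q^n\chi\to q\chi$ in $L^2(H^{-s})$. The remaining terms converge because $w^n$, $D_0w^n$, $S_nF$ and $S_ng$ converge in $L^2$. ∎

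We have $Y(\chi u)=\chi Yu+u(\partial_t\chi+b\cdot D\chi)$. So Theorem 1.2 applies locally to every weak solution.

**Lemma 2.4.** *For $w,F,g$ as in Theorem 1.2 and $\varepsilon>0$,*
$$\|w_+\|_s^2\le\varepsilon\int_{\{w>0\}}\big(|D_0w|^2+|F|^2+w|g|\big)+C_\varepsilon\|w_+\|^2 .$$

*Proof.* Take a smooth nondecreasing $\theta$ that vanishes on $(-\infty,\frac12]$, is constant on $[8,\infty)$, and has $\theta'=1$ on $[1,4]$. For $l\in\mathbb Z$ let $z_l=2^l\theta(2^{-l}w)$, so that $0\le z_l\le C2^l$. By (1.5),
$$Yz_l=\operatorname{div}_0(\theta'F)+\theta'g-2^{-l}\theta''F\cdot D_0w ,$$
where $\theta'$ and $\theta''$ vanish outside $\Omega_l=\{2^{l-1}<w<2^{l+3}\}$. Lemma 2.3(ii) gives
$$\|z_l\|_s^2\le\varepsilon\int_{\Omega_l}\big(|D_0w|^2+|F|^2+w|g|\big)+C_\varepsilon\|z_l\|^2 .$$
The sets $\Omega_l$ have bounded overlap, and $\sum_lz_l^2\le Cw_+^2$.

If $0\le\tau'<\tau$ and $2\le2^{-l}\tau<4$, then $2^l(\theta(2^{-l}\tau)-\theta(2^{-l}\tau'))\ge(\tau-\tau')/2$. Therefore
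$$|w_+(x)-w_+(x')|^2\le4\sum_l|z_l(x)-z_l(x')|^2 .$$
Sum over $l$ and use (2.2). ∎

## 3. Proof of the Main Theorem

Given $t_0$, an integral curve $\gamma$ and $r\le1$, the function
$$\tilde u(t,x)=u\big(t_0+r^2t,\ \gamma(t_0+r^2t)+\delta_rx\big)$$
solves an equation of the form (1.2) with the same constants. The new drift satisfies
$$b(t,0)=0,\qquad(H_2)\text{ for }|x-y|_*\le1/r,\qquad[q]\le\lambda r^{2-\sigma}.\tag{3.1}$$
We call such an equation *normalized*, and centre its cylinders at $t_0=0$, $\gamma=0$. On each bounded set, normalized drifts are uniformly bounded.

Two integral curves satisfy
$$|\gamma(t)-\tilde\gamma(t)|_*^2\le|\gamma(t_0)-\tilde\gamma(t_0)|_*^2+\lambda|t-t_0|,\tag{3.2}$$
as long as the square root of the right side is within the range of $(H_2)$. Indeed, where $|\gamma-\tilde\gamma|_*^2$ is positive, it is locally Lipschitz. Differentiating a component that attains the maximum bounds its derivative by $\lambda$.

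**Lemma 3.1.** *Let $P,P'$ be bounded open sets with $\overline P\subset P'$, and let $u$ be a weak solution of a normalized equation in $P'$. Then $\sup_Pu\le C(P,P')\|u_+\|_{L^2(P')}$.*

*Proof.* Let $\chi\in C_c^\infty(P')$ with $0\le\chi\le1$, let $k\ge0$, and put $w=\chi(u-k)$. Then $Yw=\operatorname{div}_0F+g$, where
$$F=\chi AD_0u,\qquad g=-AD_0u\cdot D_0\chi+\chi c\cdot D_0u+(u-k)(\partial_t\chi+b\cdot D\chi).$$
Set
$$I=\int\chi^2|D_0(u-k)_+|^2,\qquad J=(1+\|\chi\|_{C^1})^2\int_{\operatorname{supp}\chi}(u-k)_+^2 .$$

Apply (1.5) with functions $\Phi$ that vanish on $(-\infty,0]$, have $0\le\Phi''\le1$, and approximate $\tau_+^2/2$. The function $\Phi(\tau)/\tau$ is $1$-Lipschitz and vanishes at $0$. So Lemma 2.1 gives $|\langle q,\Phi(w)\rangle|\le C\|w_+\|_{H^s}^2$. Integrating in $x$ and $t$, passing to the limit, and using $(H_1)$ and Young's inequality, we find
$$\sup_t\|w_+(t)\|_{L^2}^2+I\le CJ+C\|w_+\|_s^2 .$$
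Lemma 2.4 gives $\|w_+\|_s^2\le\varepsilon I+C_\varepsilon J$. Thus $w_+$ is bounded by $CJ^{1/2}$ in $L^\infty(L^2)\cap L^2(L^{p_0})$, and
$$\|w_+\|_{L^p}^2\le CJ,\qquad p=4-4/p_0>2 .$$

Now take $k_n=1-2^{-n}$ and cut-offs $\chi_n$ equal to $1$ on $P\cup\operatorname{supp}\chi_{n+1}$, with $\|\chi_n\|_{C^1}\le C2^n$. Let $V_n=\int_{\operatorname{supp}\chi_n}(u-k_n)_+^2$. Hölder's and Chebyshev's inequalities give
$$V_{n+1}\le C4^nV_n(4^{n+1}V_n)^{1-2/p}.$$
If $V_0$ is small, then $V_n\to0$, and so $u\le1$ in $P$. The lemma follows by homogeneity. ∎

After rescaling, Lemma 3.1 gives for every cylinder with $r\le1$
$$\sup_{\mathcal C_{r/2}}u\le C_0\Big(\frac1{|\mathcal C_r|}\int_{\mathcal C_r}u_+^2\Big)^{1/2}.\tag{3.3}$$

By convexity, $(H_3)$ implies, for almost every $t$,
$$b_k(t,x+e)-b_k(t,x)\in\mathcal E_ke\qquad(e\in\mathbb R^{m_{k-1}}),\tag{3.4}$$
where $e$ is added to the component $x_{k-1}$.

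**Lemma 3.2.** *Suppose that $b(t,0)=0$, $\operatorname{div}b=0$, (3.4) holds, and $(H_2)$ holds for all $x,y$. Let $w\in L^\infty(\mathbb R^{N+1})$ satisfy $D_0w=0$ and $\partial_tw+\operatorname{div}(bw)\le0$. Then $w$ is a nonincreasing function of $t$ alone.*

*Proof.* Suppose $w$ is independent of $x'=(x_0,\dots,x_{k-1})$, and write $x''=(x_k,\dots,x_d)$. Test the inequality with
$$\zeta_1(t)\,\zeta_2(x'')\,\zeta_3(x'-Le),$$
where the $\zeta_i\ge0$ are test functions, $\int\zeta_3=1$, $e\in\mathbb R^{m_{k-1}}$, and $L\to\infty$. On the support of this function:

- for $l<k$, we have $b_l=O(L^{(2l-1)/(2k-1)})=o(L)$;
- for $l>k$, $b_l$ is independent of $x'$ and so is $O(1)$;
- $b_k(t,x)=b_k(t,Le)+O(1)$, and $b_k(t,Le)/L\in\mathcal E_ke$.

Divide by $L$, and let $h_e(t)\in\mathcal E_ke$ be a weak-$*$ limit of $b_k(t,Le)/L$. We obtain
$$h_e(t)\cdot\xi(t)\ge0\quad\text{a.e.},\qquad\xi(t)=\int w(t,x'')D_k\zeta_2\,dx''.$$
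For almost every $t$ this holds for all $e$ in a countable dense set. If $\xi(t)\neq0$, a choice of $e$ close to $-E_k(\xi(t))$ contradicts (2.4). Hence $\xi=0$ for every $\zeta_2$, that is, $D_kw=0$.

By induction $w=w(t)$. Since $\operatorname{div}b=0$, the inequality becomes $w'\le0$. ∎

**Lemma 3.3.** *Given $\delta\in(0,1)$ and $T\ge2$, there are $R\ge T$ and $h,r_1\in(0,1)$ with the following property. If $r\le r_1$, $u\ge0$ is a weak solution in $\mathcal C_{Rr}$, and*
$$|\{u\ge1\}\cap\mathcal C_r|\ge\delta|\mathcal C_r|,$$
*then $u\ge h$ a.e. in $\mathcal C_{Tr}\cap\{t>t_0+2r^2\}$.*

*Proof.* Suppose the statement fails for $R=n$, $r_1=1/n$ and $h=e^{-n}$, for all large $n$. After normalization we have solutions $u_n\ge0$ in $\mathcal C_n$ satisfying the measure assumption in $\mathcal C_1$, with
$$\operatorname*{ess\,inf}_Pu_n<e^{-n},\qquad P=\mathcal C_T\cap\{t>2\}.$$
The coefficients depend on $n$ and satisfy (3.1) with $r\le1/n$.

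Let $\Psi(\tau)=-\log(1-(1-\tau)_+^3)$ for $\tau>0$. This function is $C^2$ and nonincreasing, and $\Psi''\ge(\Psi')^2$. It vanishes for $\tau\ge1$, and $-\log(3\tau)\le\Psi(\tau)\le-\log\tau$ for $\tau\le1$. Put
$$w_n=\frac1n\Psi(u_n+e^{-n})\in[0,1].$$
By (1.5),
$$Yw_n=\operatorname{div}_0(AD_0w_n)+c\cdot D_0w_n-\nu_n,\qquad\nu_n\in L^1_{loc},\quad\nu_n\ge\frac n\lambda|D_0w_n|^2 .\tag{3.5}$$

Fix a cut-off $\chi$, and let $X=\int\chi^2\nu_n$ for large $n$. Testing (3.5) with $\chi^2$ and using Lemma 2.1 gives
$$X\le C_\chi\big(1+X^{1/2}+\|\chi^2w_n\|_s\big).$$
Lemma 2.3(ii), applied to $\chi^2w_n$, gives $\|\chi^2w_n\|_s^2\le C_\chi(1+X)$. Hence $X\le C_\chi$.

It follows that $D_0w_n\to0$ in $L^2_{loc}$ and that $w_n$ is locally bounded in $L^2(H^s)$. By (3.5), $\partial_tw_n$ is locally bounded in $L^1$ in time, with values in a Sobolev space of negative order. By the Aubin–Lions–Simon lemma [18, Corollary 4], a subsequence converges in $L^2_{loc}(\mathbb R^{N+1})$ and a.e. to some $w$ with $0\le w\le1$.

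We may assume that the drifts converge weak-$*$ on bounded sets. The inequalities in $(H_2)$, the bound $|b_k|\le\lambda|x|_*^{2k-1}$, and (3.4) are closed convex conditions, so they pass to the limit. Since $[q]\to0$, the limit drift is divergence free, and $qw_n\to0$ in distributions. Thus (3.5) shows that Lemma 3.2 applies to $w$.

Each $w_n$ vanishes on a fraction $\delta$ of $\mathcal C_1$, so $w$ does too. Consequently $w=0$ for $t>1$.

On $\{u_n<2e^{-n}\}$ we have $w_n\ge1-(\log9)/n$. Therefore the part of this set in $P'=\mathcal C_{T+1}\cap\{t>1\}$ has measure tending to zero. Apply Lemma 3.1 to the solution $2-e^nu_n\le2$. For large $n$ it gives $2-e^nu_n\le1$ in $P$, a contradiction. ∎

**Proof of Theorem 1.1.** (a) Take $\delta=1/2$ and $T=2$ in Lemma 3.3. Let $m$ and $M$ be the essential infimum and supremum of $u$ on $\mathcal C_{2R\rho}(t_0,\gamma)$. If $m<M$, one of the functions
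$$\frac{2(u-m)}{M-m},\qquad\frac{2(M-u)}{M-m}$$
is at least $1$ on half of $\mathcal C_\rho(t_0-3\rho^2,\gamma)$. By Lemma 3.3, it is at least $h$ on $\mathcal C_\rho(t_0,\gamma)$. Hence
$$\operatorname*{osc}_{\mathcal C_\rho}u\le(1-h/2)\operatorname*{osc}_{\mathcal C_{2R\rho}}u .$$
Iteration and (3.3) give (1.3). Locally, $\mathcal C_\rho$ contains a Euclidean ball about its centre of radius comparable to $\rho^{2d+1}$. So $u$ has a locally Hölder continuous representative.

(b) Normalize at scale $r$, and let $m=\inf_{P_1^+}u$. Fix $\delta$ with $C_0\sqrt\delta\le1/2$, where $C_0$ is the constant in (3.3). Fix a large $T=T(\lambda)\ge4$, and take $R,h,r_1$ from Lemma 3.3. By (3.2), if $R_0$ is large and $r_0$ is small, all the cylinders used below lie in $\mathcal C_{R_0}$.

Let $z_1=(t_1,x^1)$ with $-3\le t_1\le-\frac12$ and $|x^1|_*\le2$. Let $\gamma_1$ be an integral curve through $z_1$, and let $\rho=2^{-n}\le\frac14$.

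Suppose $u\ge M>0$ on a fraction $\delta$ of $\mathcal C_\rho(t_1,\gamma_1)$. If $\rho<\frac14$, Lemma 3.3 gives $u\ge hM$ on $\mathcal C_{2\rho}(t_1+6\rho^2,\gamma_1)$. After $n-2$ such steps we reach a cylinder of radius $\frac14$, centred at a time between $t_1$ and $t_1+\frac18$. By (3.2) and the choice of $T$, one further application covers $P_1^+$. Hence $m\ge h^nM$.

Define $\kappa$ by $2^\kappa=1/h$. For every $M>\rho^{-\kappa}m$, the set $\{u\ge M\}$ therefore fills less than a fraction $\delta$ of $\mathcal C_\rho(t_1,\gamma_1)$. Applying (3.3) to $u-M$ yields
$$u(z_1)\le\rho^{-\kappa}m+\frac12\sup_{\mathcal C_\rho(t_1,\gamma_1)}u .$$
This cylinder lies within Euclidean distance $C\rho$ of $z_1$. Let $\Lambda(a)$ be the supremum of $u$ on the closed Euclidean $a$-neighbourhood of $P_1^-$. Then $\Lambda$ is bounded on $[0,\frac12]$, and
$$\Lambda(a)\le\tfrac12\Lambda(a')+C(a'-a)^{-\kappa}m\qquad(0\le a<a'\le\tfrac12).$$
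The iteration lemma of [11, Lemma 1.1] gives $\Lambda(0)\le Cm$. ∎

## 4. Proof of the Sharpness Theorem

**Proof of (a).** Start from $b_l=x_{l-1}$, and add to $b_k$ a smooth, compactly supported, divergence-free field $g(x_j)$. For $\mu>0$, choose $g$ so that
$$g(x_j)=\mu(-\mu)^{j-k}(-x_j^1,x_j^2)\qquad\text{for }|x_j|\le1,$$
where superscripts denote components. In $\mathcal C_1$, the linear form $\ell=\sum_{l=0}^j(-\mu)^lx_l^1$ satisfies $b\cdot D\ell=-\mu\ell$. Hence
$$u=\operatorname{erf}\big(\sqrt{\mu/2}\,\ell\big)$$
solves $Yu=\operatorname{div}_0D_0u$ there. We have $|u|\le1$, and for each fixed $\rho$ the oscillation of $u$ on $\mathcal C_\rho$ tends to $2$ as $\mu\to\infty$.

Now dilate $\mathcal C_1$ to $\mathcal C_r$. The perturbation becomes $r^{2k-1}g(x_j/r^{2j+1})$, whose modulus of continuity is at most
$$C_\mu r^{2k-1}\min(1,h/r^{2j+1}).$$
By concavity this is at most $\omega(h)$ as soon as $\omega(r^{2j+1})\ge C_\mu r^{2k-1}$. That holds for arbitrarily small $r$, so (1.3) cannot hold uniformly. ∎

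**Proof of (b).** The mechanism is an incompressible version of the Peano example used in [5]. Let $\psi(y)$ be even, compactly supported, smooth away from $0$, and homogeneous of degree $1+\beta$ in $\{|y|\le2\}$. Require that $\psi=y_1^\beta y_2$ where $|y_2|\le y_1\le1$. Then $U=(-\partial_2\psi,\partial_1\psi)$ is odd, divergence free, and of class $C^\beta$.

Put $w=y_2/y_1$ and $p=|v|/y_1^\beta$, and consider
$$G=\{0<y_1\le1,\ |w|\le1,\ p\le\tfrac12\}.$$
On $G$ we have $Yy_1=-\kappa y_1^\beta$ with $\frac12\le\kappa\le\frac32$. It follows that
$$Yw^2\ge y_1^{\beta-1}(w^2-2|w|p)\ge-p^2y_1^{\beta-1},\qquad Yp^2\ge\beta p^2y_1^{\beta-1}.$$
Let $K=8/\beta$, $M=8K/(1-3\beta)$, and
$$B=\tfrac12+My_1^{1-3\beta}-Ly_1^{1-\beta}-2Lt-2w^2-Kp^2 .$$
Choose $L\ge M+2$ so large that $My_1^{1-3\beta}-Ly_1^{1-\beta}\le\frac12$ on $(0,1]$. The inequalities above give
$$YB<-4Ky_1^{-2\beta}=\Delta_vB\qquad\text{on }G.$$
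For $t\ge0$ we have $B\le1$, and $B\le-1$ wherever $|w|=1$, $p=\frac12$ or $y_1=1$.

Cutting off $\psi$ near the origin gives smooth, odd, divergence-free fields $U_n\to U$ uniformly, with $U_n=U$ for $|y|\ge1/n$. Let $G_n=G\cap\{y_1\ge1/n\}$. Let $u_n$ be the smooth solution of the Cauchy problem with drift $v+U_n$ and smooth initial data that are odd in $(v,y)$, bounded by $1$, supported in a fixed ball, and equal to $1$ on $G_n$. Then $u_n$ is odd, $|u_n|\le1$, and $D_vu_n$ is bounded in $L^2$.

We claim that $u_n\ge B$ on $[0,1]\times G_n$. A negative minimum of $u_n-B$ would have $t>0$, $|w|<1$, $p<\frac12$ and $y_1<1$. At that point $\partial_{y_1}(u_n-B)\ge0$ and $Yy_1<0$. Hence $(Y-\Delta_v)(u_n-B)\le0$ there, which contradicts $YB<\Delta_vB$.

A weak limit $u$ of $u_n$ is an odd, bounded weak solution with $u\ge B$ a.e. on $(0,1)\times G$. For small $t>0$, every neighbourhood of $(t,0,0)$ contains sets of positive measure where $u>\frac14$ and where $u<-\frac14$. So $u$ has no continuous representative. ∎

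**Proof of (c).** Let $t_n=-2^{-n}$. Choose a smooth function $\tau(t)$ on $[-1,0)$, comparable to $|t|$, with $\tau'$ bounded and $\tau'=1$ near every $t_n$. For $t>0$ let $\tau=t$. Put
$$G=\operatorname{erf}\big(v/\sqrt{4\tau}\big),\qquad H=G_{vv}-G_t=(1-\tau')G_{vv}.$$
For $t>0$ take $u=G$, $U=0$ and $A=1$. For $t<0$ we correct $G$ on each interval $[t_n,t_{n+1}]$ separately.

Choose $\zeta\in C_c^\infty(t_n,t_{n+1})$, with $0\le\zeta\le1$, equal to $1$ near the support of $1-\tau'$ in this interval. Fix nonzero $\phi_1,\phi_2\in C_c^\infty(0,1)$ with disjoint supports, and a small $\kappa>0$. Divide $[-1,1]$ into cells $I_i=[i\varepsilon,(i+1)\varepsilon]$, where $1/\varepsilon$ is a large integer depending on $n$. On $I_i$ define
$$\Theta=\kappa\varepsilon^3\zeta G_v\Big[\phi_1\Big(\frac v\varepsilon-i\Big)\sin\vartheta+\phi_2\Big(\frac v\varepsilon-i\Big)\cos\vartheta\Big],\qquad\vartheta=\frac{y-i\varepsilon t}{\varepsilon^3},$$
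and set $u=G+\Theta_{vv}$.

Write $Y_0=\partial_t+v\partial_y$. Below, $C$ is absolute, and $C_n$ may depend on $n$ and $\kappa$ but not on $\varepsilon$. The function $G_v$ is smooth and positive, and $Y_0\vartheta=\varepsilon^{-2}(v/\varepsilon-i)$. So for small $\varepsilon$,
$$|\Theta_{vvv}|+|(Y_0\Theta)_v|+|\Theta_y|\le C\kappa G_v,\qquad|\Theta_{vv}|\le C_n\varepsilon .$$
Where $\zeta=1$,
$$u_y=\kappa\varepsilon^{-2}G_v\big(\phi_1''\cos\vartheta-\phi_2''\sin\vartheta\big)+O(C_n\varepsilon^{-1}).$$
The supports of $\phi_1$ and $\phi_2$ are disjoint, so $\int_{I_i}u_y^2\,dv\ge\varepsilon^{-3}/C_n$ there, for every $y$. On $I_i$ define
$$U=u_y\,\frac{\int_{I_i}H\,dv}{\int_{I_i}u_y^2\,dv},$$
with $U=0$ where $\tau'=1$ or $|v|\ge1$. This function is smooth, and
$$|U|\le C_n\varepsilon^2,\qquad|U_v|\le C_n\varepsilon,\qquad|U_y|\le C_n\varepsilon^{-1}.$$
Interpolation gives $[U]_{C_y^\beta}\le C_n\varepsilon^{2-3\beta}$, which tends to zero with $\varepsilon$.

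The function $Uu_y-H$ has zero integral over each cell. Hence $W=\int_{-1}^v(Uu_y-H)\,dv'$ satisfies $|W|\le C_n\varepsilon$. Using $Y_0\Theta_{vv}=(Y_0\Theta)_{vv}-2\Theta_{yv}$, we get
$$u_t+(v+U)u_y=\partial_v\big(G_v+(Y_0\Theta)_v-2\Theta_y+W\big)=(Au_v)_v,$$
where
$$A=\frac{G_v+(Y_0\Theta)_v-2\Theta_y+W}{G_v+\Theta_{vvv}},\qquad|A-1|\le C\kappa+C_n\varepsilon .$$
Choose first $\kappa$ and then each $\varepsilon=\varepsilon_n$ so that the stated bounds hold and $|u-G|\le2^{-n}$. Near each $t_n$ we have $u=G$, $U=0$ and $A=1$, so the pieces join smoothly.

As $t\to0$, $u\to\operatorname{sign}v$. The integrals in $v$ of $u_v^2$ and of $|Uu_y|$ are $O(|t|^{-1/2})$. So $u_v\in L^2_{loc}$ and $Uu_y\in L^1_{loc}$, and the equation holds in distributions across $t=0$.

Finally, stop the construction at $t_n$ and continue by the heat equation. This gives smooth coefficients, and smooth solutions that are uniformly bounded but not equicontinuous. For $\beta\ge1/3$ these coefficients satisfy $(H_1)$–$(H_3)$, and $(H_4)$ with $\sigma=3(1-\beta)$, uniformly in $n$. This $\sigma$ can be made arbitrarily close to $1$. ∎
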